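\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ov}{\overline}

\begin{document}

\title[Milyutin maps and spaces of bounded continuous functions]
{Milyutin maps and the isomorphic classification of spaces of bounded continuous functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Milyutin maps, bounded continuous functions, complemented subspaces, complete metric spaces, well-quasi-orders}

\begin{abstract}
We classify up to isomorphism the Banach spaces $C^*(X)$ of bounded continuous functions on Polish spaces and, more generally, on completely metrizable spaces of weight below the first real-valued measurable cardinal. The criterion is topological, and the restriction on the weight is sharp. We also show that every completely metrizable $X$ has a closed $0$-dimensional subspace $Z$ with $C^*(X)$ isomorphic to $C^*(Z)$.
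\end{abstract}
\maketitle

\section{Introduction}

Apart from \v{C}ech--Stone compactifications and spaces of measures on them, all topological spaces below are metrizable. A \emph{complete} space is a completely metrizable one, and maps are continuous. The Banach space of bounded continuous real functions on $X$ is denoted by $C^*(X)$. For Banach spaces, $E\cong F$ means that they are isomorphic, and $E\le_cF$ that $E$ is isomorphic to a complemented subspace of $F$.

Let $\hat P(X)$ be the space of Radon probability measures on $X$ with the weak topology. A map $f\colon T\to S$ is a \emph{Milyutin map} if it has a \emph{choice map}, that is, a map $g\colon S\to\hat P(T)$ with $\supp g(x)\subset f^{-1}(x)$ for all $x$. Such maps were invented in order to classify function spaces. Milyutin \cite{mi} used them to prove that $C(K)\cong C(2^\omega)$ for all uncountable metric compacta $K$, see also \cite{pe,di}. Together with the theorem of Bessaga and Pe\l czy\'nski \cite{bp} on countable compacta, this settles the compact case.

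Milyutin maps between complete spaces are now well understood. Each complete space is a perfect Milyutin image of a $0$-dimensional one \cite{ch}, and Valov \cite{va} proved that all open surjections between complete spaces are Milyutin. For the corresponding classification problem we know of partial results only. Etcheberry \cite{et} obtained $C^*(X)\cong C^*(\omega^\omega)$ for a large class of Polish spaces. Khmyleva \cite{kh} showed that $C^*(X)\not\cong C^*(Y)$ if $X$ is locally compact and separable and $Y$ is not locally compact. Cembranos and Mendoza \cite{cm} distinguished $\ell_\infty(c_0)$ from $c_0(\ell_\infty)$. The aim of this paper is to solve the problem.

Let $S\subset X$ and $T\subset Y$. We call a map $f\colon T\to S$ \emph{balanced} if a set $D\subset T$ is relatively compact in $Y$ exactly when $f(D)$ is relatively compact in $X$. Perfect maps between closed sets are balanced. We write $X\preceq Y$ if
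\begin{quote}
$X$ is a finite union of locally closed sets, each of which is the image of a subset of $Y$ under a balanced perfect map.
\end{quote}
For example, $[0,\omega^2]\preceq[0,\omega]$, the two sets being the derived set and its complement. On the other hand, neither of the spaces $\omega$ and $[0,\omega]$ is $\preceq$ the other.

A cardinal is \emph{measure-free} if no countably additive probability defined on all its subsets vanishes on points. Equivalently, it is smaller than every real-valued measurable cardinal. By Ulam's theorem this holds for $\aleph_0$ and for all cardinals below the first weakly inaccessible one. It is consistent that it holds for all cardinals.

\begin{thm}\label{A}
Let $X$ and $Y$ be infinite complete spaces of measure-free weight, for instance Polish spaces. Then $C^*(X)\cong C^*(Y)$ if and only if $X\preceq Y$ and $Y\preceq X$.
\end{thm}

Theorem \ref{A} rests on a converse to Milyutin's method: whenever a complemented embedding exists, one can be built from finitely many Milyutin maps and extension operators. The given operators are assumed to be continuous for the norm only.

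\begin{thm}\label{B}
For complete spaces $X$ and $Y$, with $Y$ infinite, consider the conditions:
\begin{enumerate}
\item[(a)] $C^*(X)\le_cC^*(Y)$;
\item[(b)] $X\preceq Y$;
\item[(c)] $X\preceq Y$ is witnessed by Milyutin maps (by homeomorphisms, if $\dim X=0$).
\end{enumerate}
Then {\rm(b)}$\Leftrightarrow${\rm(c)}$\Rightarrow${\rm(a)}. If the weight of $Y$ is measure-free, then also {\rm(a)}$\Rightarrow${\rm(b)}. If $\kappa$ is the least cardinal which is not measure-free, then both this implication and Theorem \ref{A} fail for some spaces of weight $\kappa$.
\end{thm}

The next theorem needs no assumption on the weight. Its first part extends Milyutin's theorem to all complete spaces.

\begin{thm}\label{C}
The following hold for infinite complete spaces.
\begin{enumerate}
\item Every $X$ has a closed subspace $Z$ with $\dim Z=0$ and $C^*(X)\cong C^*(Z)$.
\item $C^*(X)\cong C^*(X)\oplus C^*(X)$.
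\item If $C^*(X)\le_cC^*(Y)\le_cC^*(X)$, then $C^*(X)\cong C^*(Y)$.
\item For every sequence $(X_n)$ there are $n<m$ with $C^*(X_n)\le_cC^*(X_m)$.
\end{enumerate}
\end{thm}

Completeness itself can be read from the Banach space. For the topology of pointwise convergence, a result of this kind is due to Baars, de Groot and Pelant \cite{bgp}.

\begin{thm}\label{D}
Let $X$ be metrizable, and let $Y$ be complete of measure-free weight. If $C^*(X)\le_cC^*(Y)$, then $X$ is complete.
\end{thm}

We finish with two consequences. In the second one, the sufficiency for $\kappa=\omega$ goes back to \cite{et}.

\begin{cor}\label{E}
The spaces $C^*(X)$ with $X$ Polish fall into exactly $\aleph_1$ isomorphism classes.
\end{cor}

\begin{cor}\label{F}
Let $\kappa$ be an infinite measure-free cardinal with the discrete topology, and let $X$ be metrizable. Then $C^*(X)\cong C^*(\kappa^\omega)$ if and only if $X$ is complete, has weight $\kappa$ and contains a closed copy of $\kappa^\omega$. In particular, $C^*(X)\cong C^*(\omega^\omega)$ if and only if $X$ is Polish and not $\sigma$-compact.
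\end{cor}

In Section 2 we introduce a well-quasi-ordered family of $0$-dimensional model spaces. In Section 3 we cut every complete space into finitely many Milyutin images of subsets of models which it contains. In Section 4 we show that operators carry models from one space to another. Building objects from a point by sums and controlling them by a better-quasi-order is Laver's idea \cite{la}; see \cite{cp} for a recent use of it in topology. Our construction of Milyutin maps from partitions of unity adapts the classical one \cite{pe,di,ch}. Atoms of the measures representing an operator, and semi-continuity of their norms, are also established tools, see for example \cite{pl}.

\section{Preliminaries}

This section contains the linear facts we need and the definition of the models. A balanced perfect Milyutin map will be called an \emph{M-map}. The restriction of an M-map to the preimage of any set is again an M-map. A map $f\colon T\to S$, where $T\subset Y$ and $S\subset X$, is balanced and perfect exactly when the following hold for all sequences $(z_k)$ in $T$:
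\begin{itemize}
\item[(P1)] if $(z_k)$ converges in $Y$, then a subsequence of $(f(z_k))$ converges in $X$;
\item[(P2)] if $f(z_k)\to x\in X$, then a subsequence of $(z_k)$ converges in $Y$, and its limit is in $T$ if $x\in S$.
\end{itemize}

For a locally closed $S\subset X$, let $C_0^*(S)$ consist of all $h\in C^*(S)$ whose extension by $0$ to $\ov S$ is continuous. Equivalently, $h(x_k)\to0$ for each sequence in $S$ which is relatively compact in $X$ and has no cluster point in $S$. If $S$ is closed, then $C_0^*(S)=C^*(S)$.

\begin{lem}\label{lin}
Let $S$ be locally closed in $X$.
\begin{enumerate}
\item If $S'\subset S$ is locally closed, then $C_0^*(S')\le_cC_0^*(S)$.
\item If $X$ is a finite union of locally closed sets $S_i$, then $C^*(X)$ is a finite direct sum of spaces each of which is $\le_c$ some $C_0^*(S_i)$.
\item If $T\subset Y$ and $f\colon T\to S$ is an M-map, then $C_0^*(S)\le_cC^*(Y)$.
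\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be closed in $S$. Dugundji's theorem \cite{du} gives a linear extension operator of norm one from $C^*(F\cup(\ov S\setminus S))$ to $C^*(\ov S)$. Therefore $C_0^*(S)\cong C_0^*(F)\oplus C_0^*(S\setminus F)$, which implies (1). For (2), write each $S_i$ as a difference of two closed sets and split successively along all these closed sets.

(3) If $N\subset S$ is closed in $X$, then $f^{-1}(N)$ is closed in $Y$ by (P1) and (P2). Hence $T$ is locally closed. Let $g$ be a choice map and $u(h)(x)=\int h\,dg(x)$. A sequence in $T$ is relatively compact without cluster points in $T$ if and only if its image is relatively compact without cluster points in $S$. Since $|u(h)(x)|\le\max_{f^{-1}(x)}|h|$, it follows that $u$ maps $C_0^*(T)$ into $C_0^*(S)$ and has the right inverse $h\mapsto h\circ f$. Now apply (1) in $Y$.
\end{proof}

A \emph{pair} is a non-empty set $M$ together with a complete space $\ov M$ containing it densely. Relative compactness of subsets of $M$ refers to $\ov M$. Topological sums of pairs are pairs. Given a complete $X$ and a fixed $S\subset X$, a \emph{copy of $M$ in $V\subset X$} is a closed embedding $e\colon\ov M\to X$ with $e(\ov M)\subset V$ and $e(M)\subset S$. We identify it with $e(\ov M)$. For copies in another pair $N$ we take $X=\ov N$ and $S=N$.

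Let $I_n$ be non-empty discrete spaces and $M_n$ pairs, $n\ge0$. Put $I^{(n)}=I_0\times\dots\times I_{n-1}$ and
$$O(I_n;M_n)=\bigsqcup_nI^{(n)}\times M_n,\qquad B(I_n;M_n)=O(I_n;M_n)\sqcup\prod_nI_n.$$
The set $\prod I_n$ is the \emph{core}. Both are pairs with ambient space $B(I_n;\ov M_n)$. We regard this space as a closed subset of $\prod_n(I_n\sqcup\ov M_n\sqcup\{*\})$ by padding finite sequences with $*$. The \emph{cone} $[s]$, $s\in I^{(n)}$, consists of all sequences beginning with $s$. The cones $[t|n]$ form a base at a core point $t$.

The letter $\kappa$ stands for $1$, $2$ or an infinite cardinal. A set is \emph{$\kappa$-small} if it is finite or has cardinality at most $\kappa$. For $\kappa\ge2$, a non-empty closed set $F\subset X$ is \emph{$\kappa$-perfect} if every open set meeting $F$ contains a subset of $F$ of cardinality $\kappa$ which is closed and discrete in $X$. Thus $2$-perfect means perfect.

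\begin{lem}\label{ass}
Let $X$ be complete and $S\subset X$.
\begin{enumerate}
\item If every punctured neighborhood of $x$ contains a copy of each $M_n$, then every neighborhood of $x$ contains a copy of $O(1;M_n)$, and of $B(1;M_n)$ if $x\in S$.
\item Let $F$ be $\kappa$-perfect and let the $I_n$ be $\kappa$-small. If every open set meeting $F$ contains a copy of each $M_n$, then every such set $V$ contains a copy of $O(I_n;M_n)$, and of $B(I_n;M_n)$ if $F\cap V\subset S$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose the copies one after another, in punctured balls with radii tending to $0$ which miss the earlier copies.

(2) Fix a complete metric. Construct open sets $V_s\subset V$, $s\in I^{(n)}$, which meet $F$ and have diameter at most $2^{-n}$. Given $V_s$, choose a discrete family of such sets $V_{si}$, $i\in I_n\cup\{*\}$, with closures in $V_s$. Send $\{s\}\times\ov M_n$ onto a copy in $V_{s*}$, and a core point $t$ to the point of $\bigcap_n\ov{V_{t|n}}$, which lies in $F$. This map is continuous and injective. By discreteness at each level, a sequence converges whenever its image does. So the map is a closed embedding.
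\end{proof}

Fix an infinite cardinal $\theta$ not less than the weights of the spaces considered, and let $\kappa\le\theta$. We define \emph{models} recursively. A model is a pair, taken together with its construction, and it has a \emph{label} and \emph{constituents}.
\begin{itemize}
\item A point is a model with label $\bullet$ and no constituents.
\item Let $\kappa$ be infinite and $\mathcal W$ a non-empty directed set of at most $\kappa$ models. The topological sum of $\kappa$ copies of each member of $\mathcal W$ is a model $L_\kappa(\mathcal W)$, with label $L_\kappa$ and set of constituents $\mathcal W$.
\item Let $W_0\le W_1\le\cdots$ be models, none labelled $O_1$ if $\kappa=1$. Then $B(\kappa;W_n)$ and, for $\kappa\ne2$, $O(\kappa;W_n)$ are models with labels $B_\kappa$ and $O_\kappa$, and with constituents $W_n$.
\end{itemize}
Labels with the same letter are ordered by their subscripts, and different letters are incomparable. The relation $W\le W'$ is defined along with the models. It holds if either $W$ is $\le$ a constituent of $W'$, or the label of $W$ is at most that of $W'$ and each constituent of $W$ is $\le$ some constituent of $W'$. In other words, there is a strictly increasing map between the construction trees which does not decrease labels. Hence $\le$ is a quasi-order.

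Laver's tree theorem \cite[\S2]{la} says that rooted trees of height at most $\omega$, labelled by a better-quasi-order, are better-quasi-ordered by injective meet-preserving maps which do not decrease labels. Our labels form a finite union of well-orders, which is a better-quasi-order. Therefore the models are \emph{well-quasi-ordered}: every sequence of models has an increasing subsequence. We use two standard consequences:
\begin{itemize}
\item[(Q1)] every non-empty family of lower sets of models has a minimal member;
\item[(Q2)] every set $\mathcal E$ of models is a finite union of directed sets which are lower sets in $\mathcal E$.
\end{itemize}

\begin{lem}\label{mod}
Let $W$ be a model.
\begin{enumerate}
\item If $W\le W'$, then $W$ has a copy in $W'$.
\item If $W$ has label $L_\kappa$ and each of its constituents is $\le W_j$ for at least $\kappa$ indices $j$, then $W$ has a copy in $\bigoplus_jW_j$.
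\item If the letter of $W$ is not $L$, then $\ov W$ has a \emph{center}, i.e., a point each neighborhood of which contains a copy of $W$.
\item If the label of $W$ is not $\bullet$, $B_1$ or $O_1$, then $W$ contains two disjoint copies of itself.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows by induction on $W'$, using Lemma \ref{ass} for the letters $B$ and $O$. For (2), place the $\kappa$ summands one at a time. By Lemma \ref{ass} every core point is a center, which gives (3). Item (4) is clear for the letter $L$, and otherwise there are two distinct centers.
\end{proof}

\begin{lem}\label{lf}
Suppose that models $W_j$ have copies in an open set $V\subset X$, and that these copies form a locally finite family in $X$. Then, after finitely many indices are deleted, $\bigoplus_jW_j$ has a copy in $V$ (or no index remains).
\end{lem}

\begin{proof}
Every model is a topological sum of models whose letter is not $L$. So we may assume that each copy has a center $y_j$. Take a maximal disjoint family of sequences $j_0,j_1,\dots$ of distinct indices with $W_{j_0}\le W_{j_1}\le\cdots$. Only finitely many indices are left over, and we delete them. For $j=j_n$ in one of these sequences, put $T_j=\{y_{j_m}:m\ge n\}$. As $j\mapsto y_j$ is finite-to-one, each $T_j$ is countably infinite and each point lies in finitely many $T_j$. Hence the intersection graph of the $T_j$ has countable components, and we can choose distinct points $z_j\in T_j$ by induction in each component. They form a closed discrete set, so they have a discrete family of neighborhoods in $V$. The neighborhood of $z_j$ contains a copy of $W_j$.
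\end{proof}

\section{Milyutin images of models}

Here we establish the structure of complete spaces, and deduce Theorem \ref{C} and Corollary \ref{E}.

Fix a complete space $X$ with a complete metric $d\le1$, and a set $S\subset X$. A closed set $F\subset X$ is a \emph{kernel} for a label if it is
\begin{itemize}
\item empty, for $L_\kappa$;
\item finite, for $B_1$; compact, for $B_2$ and $O_1$;
\item of weight at most $\kappa$, for $B_\kappa$ and $O_\kappa$ with $\kappa$ infinite;
\end{itemize}
and if, in addition, $F\cap S=\varnothing$ when the letter is $O$.

A closed set $A\subset X$ has \emph{type $\bullet$} if it is finite. Let $W$ be another model, whose label has subscript $\kappa$. Then $A$ has \emph{type $W$} if it contains a kernel $F$ for this label such that every closed set $Q\subset A\setminus F$ is the union of a $\kappa$-small locally finite family of closed sets, each having the type of a constituent of $W$. A set may have many types. Type $W$ is preserved by closed subsets and by finite unions. By induction on $W'$, it implies type $W'$ whenever $W\le W'$.

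We say that a pair $M$ \emph{dominates} a closed set $A$ if there is an M-map from a subset of $M$ onto $A\cap S$. In this case $M$ dominates all closed subsets of $A$, and every pair containing a copy of $M$ dominates $A$.

\begin{pro}\label{mil}
If $A$ has type $W$, then $A$ is covered by the relative interiors of finitely many closed subsets dominated by $W$.
\end{pro}

\begin{proof}
We use induction on $W$, the case of a point being trivial. Let $\kappa$ and $F$ be as in the definition of type.

\smallskip
\textit{Claim. Every closed $Q\subset A\setminus F$ is dominated by a $\kappa$-small topological sum of constituents of $W$.}

Write $Q=\bigcup A_i$ as in the definition. For a finite set $a$ of indices, $A_a=\bigcup_{i\in a}A_i$ has the type of one constituent, because the constituents are directed. The sets $Q\setminus\bigcup_{i\notin a}A_i\subset A_a$ form an open cover of $Q$. Applying the inductive hypothesis to each $A_a$, we obtain a $\kappa$-small locally finite partition of unity $(\phi_j)$ on $Q$ whose closed supports $P_j$ are dominated by constituents. Let $f_j\colon Z_j\to P_j\cap S$ be the M-maps and $g_j$ their choice maps. By local finiteness, the resulting map $\bigoplus Z_j\to Q\cap S$ satisfies (P1) and (P2), and $\sum\phi_jg_j$ is a choice map for it. This proves the claim.

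\smallskip
For the letter $L$, take $Q=A$. So let the letter be $B$ or $O$. For the label $B_1$ we first cover $A$ by the relative interiors of finitely many closed sets, each containing at most one point of $F$. Thus in that case we may assume $|F|\le1$. We now show that $W$ dominates $A$.

For every $n\geq 0$ choose a locally finite partition of unity $\{\phi_{n,i}:i\in I_n\}\cup\{\psi_n\}$ on $A$, with zero functions allowed, as follows. The closed support $Q_n$ of $\psi_n$ misses $F$. The closed support $P_{n,i}$ of $\phi_{n,i}$, if non-empty, lies in a ball of radius $2^{-n}$ centered in $F$. The set $I_n$ is non-empty and $\kappa$-small, and it is a singleton for the label $B_1$. The claim provides $\kappa$-small sums $M_n$ of constituents, sets $Z_n\subset M_n$, and M-maps $f_n\colon Z_n\to Q_n\cap S$ with choice maps $g_n$. For $s\in I^{(n)}$ put
$$P_s=A\cap\bigcap_{k<n}P_{k,s_k},\qquad \phi_s=\prod_{k<n}\phi_{k,s_k}.$$
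If $t$ is a core point and all $P_{t|n}$ are non-empty, their intersection is a point $p(t)\in F$. Let $Z\subset B(I_n;M_n)$ consist of the core points with $p(t)\in S$ and of the sets $\{s\}\times f_n^{-1}(P_s)$, $s\in I^{(n)}$. Define $f\colon Z\to A\cap S$ by $f(t)=p(t)$ and $f(s,z)=f_n(z)$.

Since $f(Z\cap[s])\subset P_s$, the map $f$ is continuous and satisfies (P1). Suppose $f(z_k)\to x$. By local finiteness, the $z_k$ meet only finitely many cones of each level. After passing to a subsequence, there are two possibilities. If all $z_k$ lie in one set $\{s\}\times M_n$, we apply (P2) for $f_n$. Otherwise $z_k$ tends to a core point $t$, and $p(t)=x$. So (P2) holds.

For $x\in A\cap S$ define
$$g(x)=\begin{cases}\sum_n\sum_{s\in I^{(n)}}\phi_s(x)\psi_n(x)\,\delta_s\otimes g_n(x),&x\notin F,\\[2pt]
\bigotimes_n\sum_{i\in I_n}\phi_{n,i}(x)\delta_i,&x\in F.\end{cases}$$
The first sum is finite, since $\psi_n(x)=1$ when $2^{-n}<d(x,F)$. In both cases $g(x)$ is a probability measure on $f^{-1}(x)$. Moreover, $g(x)([s])=\phi_s(x)$, and the part of $g(x)$ on $\{s\}\times M_n$ is $\phi_s(x)\psi_n(x)\delta_s\otimes g_n(x)$.

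To check continuity, take $h\in C^*(Z)$, a compact $K\subset A\cap S$ and $\varepsilon>0$. For large $m$, the oscillation of $h$ on each set $[s]\cap f^{-1}(K)$, $s\in I^{(m)}$, is less than $\varepsilon$. So, for suitable constants $c_s$, the function $g(x)(h)$ is within $\varepsilon$ on $K$ of
$$\sum_{n<m}\sum_{s\in I^{(n)}}\phi_s(x)\psi_n(x)\,g_n(x)\big(h(s,\cdot)\big)+\sum_{s\in I^{(m)}}c_s\phi_s(x).$$
On $K$ this is a finite sum of continuous functions. Hence $g$ is continuous and $f$ is an M-map.

It remains to place $Z$ in $W$. For the letter $O$ we have $Z\subset O(I_n;M_n)$, since $F\cap S=\varnothing$. Unless the label is $O_1$, Lemma \ref{ass} applied to the core of $\ov W$ gives a copy in $W$ of $B(I_n;M_n)$ or $O(I_n;M_n)$, according to the letter. For the label $O_1$, both $O(I_n;M_n)$ and $W$ are countable topological sums of constituents. In both, a set is relatively compact if and only if its trace on every summand is. So putting the summands of the former into distinct summands of $W$ gives a balanced embedding, which suffices.
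\end{proof}

\begin{pro}\label{str}
Let $S$ be open and dense in $X$. Then $X$ is a finite union of closed sets, each having the type of a model which has a copy in $X$.
\end{pro}

\begin{proof}
For an open $V$, let $\mathcal D(V)$ be the lower set of models having a copy in $V$. A closed set is \emph{$V$-finite} if it is a finite union of closed sets with types in $\mathcal D(V)$. It is \emph{good} if each of its closed subsets $A$ is $V$-finite for every open $V\supset A$. We show that $X$ is good.

\smallskip
\textit{Claim. A locally finite union of good sets is good.}

Let $A$ be a closed subset of such a union and $V\supset A$ open. Expand the traces of the good sets on $A$ to a locally finite family of open subsets of $V$, and use goodness in each of them. This writes $A$ as a locally finite union of closed sets $A_j$, $j\in J$, whose types $W_j$ have a locally finite family of copies in $V$. Finitely many $A_j$ can be set aside. So, by Lemma \ref{lf}, we may assume that $\bigoplus_JW_j$ has a copy in $V$.

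Under this assumption we prove that $\bigcup_JA_j$ is $V$-finite by induction on $\kappa=|J|$. The finite case is clear. For infinite $\kappa$, use (Q1) to choose $J'\subset J$ with $|J'|<\kappa$ such that the lower set generated by $\{W_j:j\notin J'\}$ is minimal. Then each $W_j$ with $j\notin J'$ is $\le W_k$ for $\kappa$ indices $k$. By (Q2), $\{W_j:j\notin J'\}$ is a finite union of directed sets $\mathcal W$. For each of them, $\bigcup\{A_j:W_j\in\mathcal W\}$ has type $L_\kappa(\mathcal W)$, and this model is in $\mathcal D(V)$ by Lemma \ref{mod}(2). The inductive hypothesis applies to $J'$, and the claim follows.

\smallskip
Let $H$ be the closed set of points without a good neighborhood. By the claim and paracompactness, all closed sets missing $H$ are good. Suppose $H\ne\varnothing$. Choose an open $V_0$ meeting $H$, with $V_0\subset S$ if $H$ meets $S$. After shrinking $V_0$, one of the following holds:
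\begin{itemize}
\item $H\cap V_0$ is a point, and we put $\kappa=1$;
\item $\ov{H\cap V_0}$ is compact and perfect, and we put $\kappa=2$;
\item $H\cap V_0$ is nowhere locally compact, and all its non-empty open subsets have the same infinite weight $\kappa$.
\end{itemize}
In the last case $\ov{H\cap V_0}$ is $\kappa$-perfect. Indeed, an open set meeting it contains an infinite discrete sequence of open sets meeting it. The weight of an infinite metric space is the supremum of the cardinalities of its $1/n$-separated subsets. So in the traces of these open sets we can choose separated subsets whose union has cardinality $\kappa$.

By (Q1) we can shrink $V_0$ once more, so that there is a set $\mathcal E$ with the following property. For all open $V\subset V_0$ meeting $H$,
\begin{equation}\label{stab}
\mathcal E=\mathcal D(V\setminus H)\ \text{ if }\kappa=1,\qquad\mathcal E=\mathcal D(V)\ \text{ if }\kappa\ge2.
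\end{equation}
We have $\bullet\in\mathcal E$. Otherwise, by density of $S$, the set $V_0$ would be an isolated point belonging to $S$, and such a point is good. Let $\ell$ be the label $B_\kappa$ if $H$ meets $S$. If it does not, let $\ell=O_\kappa$, with $O_1$ in place of $O_2$. If $\ell$ is $B_1$ or $O_1$, remove from $\mathcal E$ the models labelled $O_1$ and call the rest $\mathcal E'$. Otherwise let $\mathcal E'=\mathcal E$. Write $\mathcal E'=\mathcal J_1\cup\dots\cup\mathcal J_r$ as in (Q2), with all $\mathcal J_t$ non-empty.

We reach a contradiction by showing that every closed $A\subset V_0$ is $V$-finite whenever $V$ is open and $A\subset V\subset V_0$. We may assume that $F=A\cap H$ is non-empty. The sets $\{x\in A:2^{-n-1}\le d(x,F)\le2^{-n}\}$ are good and lie in $V\setminus H$. Decomposing each of them, we write $A\setminus F$ as a countable union of closed sets $A_j$ with types $W_j\in\mathcal E$. For each $\varepsilon>0$, all but finitely many $A_j$ lie within $\varepsilon$ of $F$.

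If $W_j\in\mathcal E'$, choose $t(j)$ with $W_j\in\mathcal J_{t(j)}$ and put $F_j=\varnothing$. Otherwise $W_j$ has label $O_1$. Its constituents then form an increasing sequence in $\mathcal E'$, so they all lie in one $\mathcal J_{t(j)}$. In this case let $F_j\subset A_j\setminus S$ be a compact kernel witnessing the type of $A_j$. Put
$$A^t=F\cup\bigcup_{t(j)=t}A_j,\qquad F^t=F\cup\bigcup_{t(j)=t}F_j.$$
The sets $A^t$ are closed and cover $A$. Each $F^t$ is a kernel for $\ell$. Indeed, $F^t$ is compact and misses $S$ if $\ell=O_1$, and $F^t=F$ in all other cases (for $B_1$, because $A\subset S$).

On a closed set $Q\subset A^t\setminus F^t$, the $A_j$ with $t(j)=t$ trace a locally finite cover, which is finite if $\kappa\le2$. Each trace has type $W_j$ or, if $W_j\notin\mathcal E'$, the type of a constituent of $W_j$. The countably many models involved are majorized by an increasing sequence in $\mathcal J_t$. Let $W^t$ be the model with label $\ell$ and this sequence of constituents. Then $A^t$ has type $W^t$. Finally, $W^t\in\mathcal D(V)$ by \eqref{stab} and Lemma \ref{ass}: use part (1) at a point of $F$ if $\ell$ is $B_1$ or $O_1$, and part (2) for $\ov{H\cap V_0}$ otherwise.
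\end{proof}

Applying Propositions \ref{str} and \ref{mil} in $\ov S$, we obtain:

\begin{cor}\label{dec}
Every locally closed subset $S$ of a complete space $X$ is a finite union of relatively closed sets $A_k$ with the following property: $A_k$ is the image under an M-map of a subset of a model $W_k$, and there is a closed embedding $\ov W_k\to X$ taking $W_k$ into $S$.
\end{cor}

\noindent\textbf{Proof of Theorem \ref{C}.}
Let $W\ne\bullet$ be a model and $E=C^*(\ov W)$. If the letter of $W$ is $L$, then $E\cong\ell_\infty(E)$. We claim that otherwise $c_0(E)\le_cE$. For $\kappa\ge2$ this holds because $B(1;\ov W)$ is a closed subspace of $\ov W$, by Lemma \ref{ass}(1). For $\kappa=1$ we have $E\cong\mathbb R\oplus(\sum_nC^*(\ov W_n))_{c_0}$, where $\mathbb R$ and $C^*(\ov W_n)$ are $1$-complemented in $C^*(\ov W_m)$ for all $m\ge n$, and the claim follows again. As $c_0(E)$ is isomorphic to its square, we get $E\cong E\oplus c_0(E)\cong c_0(E)$. In all cases, Pe\l czy\'nski's decomposition method gives $E\oplus G\cong E$ whenever $G\le_cE$.

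Apply Corollary \ref{dec} with $S=X$. Since $X$ is infinite, some $W_k$ is not a point, and it can replace those which are. Put $E_k=C^*(\ov W_k)$. By Lemma \ref{lin}, and with repetitions among the $W_k$ allowed, $C^*(X)\cong\bigoplus G_k$ where $G_k\le_cE_k\le_cC^*(X)$. Since $E_k\cong E_k\oplus E_k$,
\begin{equation}\label{nf}
C^*(X)\cong C^*(X)\oplus\bigoplus_kE_k\cong\bigoplus_k(G_k\oplus E_k)\cong\bigoplus_kC^*(\ov W_k).
\end{equation}
This proves (2). Under the hypothesis of (3), it follows from (2) that both spaces are isomorphic to $C^*(X)\oplus C^*(Y)$. For (1), let $Z$ be the union of the copies of the $\ov W_k$. Each $\ov W_k$ embeds in $\theta^\omega$, so $\dim Z=0$. By \eqref{nf} and (2), $C^*(X)\le_cC^*(Z)\le_cC^*(X)$, and (3) applies. For (4), write each $C^*(X_n)$ as in \eqref{nf}. By Higman's lemma \cite{hi}, there are $n<m$ such that each model used for $X_n$ is $\le$ a model used for $X_m$. Now use Lemma \ref{mod}(1) and item (2). \qed

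\smallskip
\noindent\textbf{Proof of Corollary \ref{E}.}
Countable compacta give $\aleph_1$ classes \cite{bp}. For the upper bound take $\theta=\omega$, so that construction trees have countable rank. Call $W$ and $W'$ equivalent if $W\le W'\le W$. A model of rank $\alpha$ is determined up to equivalence by its label and by the lower set which its constituents generate among the models of rank less than $\alpha$. A countable well-quasi-order has only countably many lower sets, because their complements are finitely generated. By induction, there are countably many equivalence classes in each rank, hence at most $\aleph_1$ in all. It remains to use \eqref{nf} and Theorem \ref{C}(3). \qed

\section{Systems of measures}

This section contains the proofs of Theorems \ref{A}, \ref{B} and \ref{D} and of Corollary \ref{F}.

Let $Y$ be complete, so that it is a $G_\delta$-set in $\beta Y$. We identify $C^*(Y)$ with $C(\beta Y)$, write $\cl$ for closure in $\beta Y$, and give the Radon measures on $\beta Y$ the weak$^*$ topology. Let $S\subset X$, and suppose that each $x\in S$ is assigned a non-empty set $\Lambda_x$ of positive measures on $\beta Y$. For $A\subset X$ and $x\in X$ put
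$$\Lambda(A)=\ov{\bigcup\{\Lambda_z:z\in A\cap S\}},\qquad\Lambda'_x=\bigcap_U\Lambda(U\setminus\{x\}),$$
where $U$ runs over the neighborhoods of $x$. We call $(\Lambda_x)$ a \emph{system on $S$} if:
\begin{itemize}
\item[(S1)] the masses of all its measures lie in an interval $[c,C]$ with $c>0$;
\item[(S2)] every $\lambda\in\Lambda'_x$, $x\in X$, is concentrated on $Y$;
\item[(S3)] if $x_n\in S$ are distinct and $\lambda_n\in\Lambda_{x_n}$, then $\lambda_n(\{y\})\to0$ for all $y\in Y$;
\item[(S4)] for each discrete family $(A_i)$ in $X$ and each $\varepsilon>0$, there is a locally finite family $(H_i)$ of closed subsets of $Y$ with $\lambda(\beta Y\setminus\cl H_i)\le\varepsilon$ for all $\lambda\in\Lambda(A_i)$;
\item[(S5)] if $x\in S$, every $\lambda\in\Lambda'_x$ majorizes a member of $\Lambda_x$.
\end{itemize}
By (S1), the sets $\Lambda(A)$ and $\Lambda'_x$ are compact and do not contain $0$.

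\begin{pro}\label{lift}
Suppose that $S$ carries a system, $W$ is a model, and some closed embedding $\ov W\to X$ takes $W$ into $S$. Then $\ov W$ is homeomorphic to a closed subset of $Y$.
\end{pro}

\begin{proof}
The conditions survive restriction, so we may take $X=\ov W$ and $S=W$. Copies in $Y$ are taken relative to the set $Y$ itself, so a copy of $W$ is just a closed embedding of $\ov W$. Call $\lambda$ \emph{$W$-rich} if $V\cap Y$ contains a copy of $W$ for every open $V\subset\beta Y$ with $\lambda(V)>0$. We prove by induction:
\begin{quote}
there is a $W$-rich $\lambda\in\Lambda(W)$, and for the labels $\bullet$ and $B_1$ it can be chosen in $\Lambda_x$ for some $x\in W$.
\end{quote}
For $\bullet$ any measure will do. Write $s(\lambda)=Y\cap\supp\lambda$. If $\lambda$ is concentrated on $Y$, every open set of positive measure meets $s(\lambda)$. We also use that $\lambda\mapsto\lambda(V)$ is lower semi-continuous for open $V$.

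\smallskip
\textit{Case 1. The label is $L_\kappa$.}
Let $W_j$, $j<\kappa$, be the summands, and let $\lambda_j\in\Lambda(W_j)$ be $W_j$-rich. By directedness there is a uniform ultrafilter on $\kappa$ containing $\{j:W'\le W_j\}$ for every constituent $W'$. Let $\lambda$ be the limit of the $\lambda_j$ along it, and suppose $\lambda(V)>\varepsilon>0$. Then $J=\{j:\lambda_j(V)>\varepsilon\}$ is in the ultrafilter. Take $H_j$ from (S4) for the family $(W_j)$. Choose open sets $G_j\supset\cl H_j$ in $\beta Y$ whose traces on $Y$ are locally finite. For $j\in J$ we have $\lambda_j(V\cap G_j)>0$, so $V\cap G_j\cap Y$ contains a copy of $W_j$. By Lemmas \ref{lf} and \ref{mod}(2), $V\cap Y$ contains a copy of $W$.

\smallskip
\textit{Case 2. The label is $B_1$ or $O_1$.}
Let $x$ be the core point, let $\lambda_n\in\Lambda(W_n)$ be given by the inductive hypothesis, and let $\lambda$ be a cluster point of $(\lambda_n)$. Then $\lambda\in\Lambda'_x$. Let $V$ be an open neighborhood of a point $y\in s(\lambda)$. For infinitely many $n$ we have $\lambda_n(V)>\lambda(V)/2$. For all large such $n$, the set $V\setminus\{y\}$ contains a copy of $W_n$. This follows from (S3) if $W_n$ has label $\bullet$ or $B_1$. Otherwise it follows from Lemma \ref{mod}(4), since the label $O_1$ is excluded. The $W_n$ increase, so every punctured neighborhood of $y$ contains copies of all of them. By Lemma \ref{ass}(1) and (S2), $\lambda$ is $W$-rich. For the label $B_1$, use (S5) to replace $\lambda$ by a minorant in $\Lambda_x$, which is still $W$-rich.

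\smallskip
\textit{Case 3. The label is $B_\kappa$ or $O_\kappa$, with $\kappa\ge2$.}
Call a closed set $Z\subset Y$ \emph{large} if for each core point $x$ there is $\lambda\in\Lambda'_x$ with $s(\lambda)\subset Z$. Large sets are non-empty. By (S2), the inclusion $s(\lambda)\subset Z$ is equivalent to the closed condition $\lambda(\beta Y\setminus\cl Z)=0$. Hence, by compactness, the intersection of a chain of large sets is large.

Let $Z_0$ be the closed set of points of $Y$ each neighborhood of which contains copies of all $W_n$. It is large: for a core point $x$, take a cluster point of $W_n$-rich measures $\lambda_n\in\Lambda(\{x|n\}\times W_n)$. Let $Z\subset Z_0$ be a minimal large set. It suffices to show that $Z$ is $\kappa$-perfect. For then, by Lemma \ref{ass}(2), any $\lambda\in\Lambda'_x$ with $s(\lambda)\subset Z$ is $W$-rich.

Let $Z'$ be the set of points each neighborhood of which contains a closed discrete subset of $Z$ of cardinality $\kappa$. It is a closed subset of $Z$. By minimality, we need only show that it is large. Fix a core point $x$.

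Suppose $\kappa=2$. Take distinct core points $x_n\to x$. By (S5) there are $\lambda_n\in\Lambda_{x_n}$ concentrated on $Z$. A cluster point $\lambda$ of this sequence lies in $\Lambda'_x$ and is supported in $\cl Z$. Isolated points of $Z$ are isolated in $\cl Z$, so by (S3) they are not in $\supp\lambda$. Thus $s(\lambda)\subset Z'$.

Suppose $\kappa$ is infinite, and fix $n$. The cones $U_i=[(x|n)i]$, $i\ne x(n)$, form a discrete family of size $\kappa$. Choose $\lambda_i\in\Lambda(U_i)$ concentrated on $Z$, and let $\lambda^n$ be their limit along a uniform ultrafilter. Let $V$ be open with $\lambda^n(V)>\varepsilon>0$, and take $H_i$ from (S4). For $\kappa$ indices $i$ we have $\lambda_i(V)>\varepsilon$, and so $V\cap Z\cap H_i\ne\varnothing$. By local finiteness, $V\cap Z$ contains a closed discrete subset of $Y$ of cardinality $\kappa$. Consequently any cluster point $\lambda$ of $(\lambda^n)$ satisfies $s(\lambda)\subset Z'$. It also belongs to $\Lambda'_x$.
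\end{proof}

Systems arise both from maps and from operators.

\begin{lem}\label{map}
If $T\subset Y$ and $f\colon T\to S$ is a balanced perfect surjection, then $\Lambda_x=\{\delta_y:f(y)=x\}$ is a system on $S$.
\end{lem}

\begin{proof}
Conditions (S1) and (S3) are clear. For (S4), the sets $f^{-1}(A_i)$ are locally finite in $Y$ by (P1), and we take their closures. Given $x\in X$, let $Q_n$ be the preimage of the ball of radius $1/n$ about $x$. By (P2), every sequence $y_n\in Q_n$ is relatively compact in $Y$. Hence $Q=Y\cap\bigcap\cl Q_n$ is compact, and each of its neighborhoods contains some $Q_n$. Therefore $\bigcap\cl Q_n=Q$, which gives (S2). If $x\in S$, then $Q=f^{-1}(x)$ by (P2), which gives (S5).
\end{proof}

For operators we need three classical facts. For the first two see \cite[Chapter VII]{ds}.
\begin{itemize}
\item (Phillips) If $(\varphi_n)$ is weak$^*$ convergent in $\ell_\infty^*$, then $\varphi_n(e_n)\to0$.
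\item (Grothendieck) Let $(\sigma_k)$ be a bounded sequence of Radon measures on a compact space. If $\sup_k|\sigma_k(G_j)|\to0$ for every disjoint sequence of open sets $G_j$, then the $|\sigma_k|$ are uniformly countably additive.
\item (Marczewski--Sikorski \cite{ms}) A finite Borel measure on a metric space of measure-free weight is concentrated on a separable set. So it is Radon if the space is complete.
\end{itemize}

\begin{lem}\label{op}
Let $X$ be metrizable, $Y$ complete of measure-free weight, and $C^*(X)\le_cC^*(Y)$.
\begin{enumerate}
\item There are positive measures $\rho_x$, $x\in X$, with $\|\rho_x\|\ge1$, such that the sets $\{\rho_x\}$ satisfy {\rm(S1)--(S4)}.
\item $X$ is a finite union of locally closed sets, each carrying a system.
\end{enumerate}
\end{lem}

\begin{proof}
Take bounded operators $u\colon C^*(X)\to C^*(Y)$ and $v\colon C^*(Y)\to C^*(X)$ with $vu=\mathrm{id}$. Put $\mu_y=u^*\delta_y$ for $y\in\beta Y$, $\nu_x=v^*\delta_x$ for $x\in X$, and $r_x(y)=\mu_y(\{x\})$. The functions $f_k=(1-k\,d(\cdot,x))^+$ decrease on $\beta X$ to the indicator of $x$. So $r_x$ is the bounded pointwise limit of the $uf_k$, and
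\begin{equation}\label{at}
\int r_x\,d\nu_x=1,\qquad\sum_{x\in X}|r_x(y)|\le\|u\|\quad(y\in\beta Y).
\end{equation}

(1) Let $\rho_x=|r_x|\cdot|\nu_x|$. Then $1\le\|\rho_x\|\le\|u\|\|v\|$, and (S3) follows from \eqref{at}.

For (S4), expand $(A_i)$ to a discrete open family $(U_i)$. Let $G_i$ be the open set of all $y\in\beta Y$ such that $|uf(y)|>\varepsilon/\|v\|$ for some $f$ of norm at most $1$ vanishing off $U_i$. The sets $G_i\cap Y$ are locally finite in $Y$. Otherwise there would be a sequence $y_n\in G_{i_n}\cap Y$ converging in $Y$, with distinct $i_n$ and with witnesses $h_n$. The functionals $a\mapsto u(\sum_ka_kh_k)(y_n)$ on $\ell_\infty$ would then contradict Phillips' lemma. For $x\in A_i$ we have $|r_x|\le\varepsilon/\|v\|$ off $G_i$, so $\rho_x(\beta Y\setminus G_i)\le\varepsilon$. Thus $H_i=Y\cap\cl G_i$ is as required.

For (S2), let $\lambda\in\Lambda'_x$. It suffices to show that $\lambda(h_k)\to0$ whenever $h_k\in C^*(Y)$ and $1\ge h_k\downarrow0$ pointwise on $Y$. Indeed, $\lambda$ is then represented by a Borel measure on $Y$, and this measure is Radon. Suppose the assertion fails. Then there are $\gamma,\eta>0$ such that $\chi_k=(h_k-\gamma)^+$ satisfies $\lambda(\chi_k)>\eta$ for all $k$. Each point of $Y$ has a neighborhood on which almost all $\chi_k$ vanish. Choose distinct points $x_k\to x$ with $\rho_{x_k}(\chi_k)>\eta$, and put $\sigma_k=\chi_k\nu_{x_k}$.

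We have $\int|r_{x_k}|\,d|\sigma_k|>\eta$, while $r_{x_k}\to0$ boundedly and pointwise on $\beta Y$ by \eqref{at}. So the $|\sigma_k|$ are not uniformly countably additive. By Grothendieck's theorem, after passing to a subsequence, there are disjointly supported $w_k\in C(\beta Y)$ of norm at most $1$ with $\inf_k|\sigma_k(w_k)|>0$. The sums $\sum_ja_j\chi_jw_j$, $a\in\ell_\infty$, are bounded and locally finite on $Y$. The functionals $a\mapsto v(\sum_ja_j\chi_jw_j)(x_k)$ converge weak$^*$ and take the value $\sigma_k(w_k)$ at $e_k$. This contradicts Phillips' lemma.

(2) Define a measure $\pi_x$ on $\beta X\times\beta Y$ by
$$\pi_x(\Phi)=\int\mu_y\big(\Phi(\cdot,y)\big)\,d\nu_x(y),\qquad\Phi\in C(\beta X\times\beta Y).$$
The integrand is continuous in $y$, so $x\mapsto\pi_x$ is weak$^*$ continuous. Testing on the functions $f_k\otimes h$ shows that the part of $\pi_x$ on $\{x\}\times\beta Y$ is $\delta_x\otimes r_x\nu_x$. Hence the part of $|\pi_x|$ on this set is $\delta_x\otimes\rho_x$. The function $\|\pi_x\|$ is lower semi-continuous, with values in $[1,\|u\|\|v\|]$. So $X$ is covered by finitely many locally closed sets
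$$S=\{x:b+\tfrac12<\|\pi_x\|\le b+1\},\qquad b=0,\tfrac12,1,\dots$$
For $x$ in one such set $S$ put
$$\Lambda_x=\{\lambda:0\le\lambda\le\rho_x,\ \|\lambda\|\ge\|\pi_x\|-b\}.$$
This set contains $\rho_x$, and its members have mass greater than $1/2$. Conditions (S2)--(S4) pass from the $\rho_x$ to their minorants.

For (S5), let $x\in S$ and $\lambda\in\Lambda'_x$. Take nets $x_i\to x$ in $S$ and $\lambda_i\to\lambda$ with $\lambda_i\in\Lambda_{x_i}$. The measures $\tau_i=|\pi_{x_i}|-\delta_{x_i}\otimes\lambda_i$ are positive of mass at most $b$, and we may assume $\tau_i\to\tau$. Passing to the limit in $\pm\pi_{x_i}\le\delta_{x_i}\otimes\lambda_i+\tau_i$ gives $|\pi_x|\le\delta_x\otimes\lambda+\tau$. Therefore
$$\|\rho_x\wedge\lambda\|=\big\||\pi_x|\wedge(\delta_x\otimes\lambda)\big\|\ge\|\pi_x\|-b,$$
that is, $\rho_x\wedge\lambda\in\Lambda_x$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{B}.}
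Clearly (c) implies (b). By Lemma \ref{lin}, (c) implies that $C^*(X)$ is $\le_c$ a finite power of $C^*(Y)$, and (a) follows from Theorem \ref{C}(2).

Assume (b), or assume (a) with the weight of $Y$ measure-free. By Lemma \ref{map} or \ref{op}, $X$ is a finite union of locally closed sets $S$ carrying systems. Decompose each $S$ as in Corollary \ref{dec}. By Proposition \ref{lift}, every $\ov W_k$ is a closed subspace of $Y$. So every $A_k$ is the image of a subset of $Y$ under an M-map $f$. If $\dim X=0$, take a choice map $g$ for $f$. The set-valued map $x\mapsto\supp g(x)$ is lower semi-continuous with compact values in $Y$. By Michael's $0$-dimensional selection theorem \cite{mc} it has a continuous selection. The restriction of $f$ to the image of this selection is a balanced homeomorphism onto $A_k$. This proves (c).

Now let $\kappa$ be the least cardinal which is not measure-free, and let $m$ be a probability witnessing this. By minimality, $m$ vanishes on sets of size less than $\kappa$. For $0<\alpha\le\kappa$, give $\alpha$ the discrete topology and let $J_\alpha=B(1;\alpha)=(\omega\times\alpha)\cup\{\infty\}$. Put $X=J_\kappa$ and $Y=\bigoplus_{0<\alpha<\kappa}J_\alpha$. Define
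$$uf=(f|J_\alpha)_\alpha,\qquad v\big((h_\alpha)_\alpha\big)(x)=\int h_\alpha(x)\,dm(\alpha).$$
For each $x$ the integrand is defined almost everywhere, and the integral is continuous in $x$ by dominated convergence. Since $vu=\mathrm{id}$, we have $C^*(X)\le_cC^*(Y)$. By Theorem \ref{C}, $C^*(X\oplus Y)\cong C^*(Y)$.

However, $X\not\preceq Y$, and hence $X\oplus Y\not\preceq Y$. Indeed, in any finite cover of $X$ some member $S$ meets infinitely many rows $\{n\}\times\kappa$ in $\kappa$ points. Let $f$ map a subset of $Y$ onto $S$. The preimage of each such row meets infinitely many summands. So we can pick points $y_k$ in distinct summands whose images lie in distinct rows. Then $f(y_k)\to\infty$ while $(y_k)$ has no cluster point, and $f$ is not balanced. \qed

\smallskip
\noindent\textbf{Proof of Theorem \ref{A}.}
Combine Theorem \ref{B} with Theorem \ref{C}(3). \qed

\smallskip
\noindent\textbf{Proof of Theorem \ref{D}.}
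Let $\widetilde X$ be a completion of $X$, fix a complete metric on $Y$, and let $\Lambda_x=\{\rho_x\}$ be as in Lemma \ref{op}(1). Fix $x\in X$ and $n\ge2$. As $D$ runs over the finite unions of open $2^{-n}$-balls of $Y$, the sets $\{\lambda\geq0:\lambda(\cl(Y\setminus D))<2^{-n}\}$ form a directed family of relatively open sets. By (S2) it covers $\Lambda'_x$. By compactness, there are such a union $D_{x,n}$ and an open neighborhood $U_{x,n}$ of $x$ in $\widetilde X$ with
$$\rho_z(\beta Y\setminus\cl D_{x,n})\le2^{-n}\qquad\text{for all }z\in(X\cap U_{x,n})\setminus\{x\}.$$
It suffices to show that $X=\bigcap_n\bigcup_xU_{x,n}$.

Suppose that $p\notin X$ lies in some $U_{x(n),n}$ for every $n$. Take distinct $z_k\in X$ converging to $p$, and a cluster point $\lambda$ of $(\rho_{z_k})$. Then $\|\lambda\|\ge1$ and $\lambda(\beta Y\setminus\cl D_{x(n),n})\le2^{-n}$. So the compact set $K=\bigcap_{n\ge2}\cl D_{x(n),n}$ has $\lambda(K)\ge1/2$. Since the metric of $Y$ is complete, $K\subset Y$. On the other hand, the points $z_k$ form a discrete family in $X$. Take $H_k$ from (S4) with $\varepsilon=1/4$. Some open neighborhood of $K$ in $\beta Y$ misses almost all $\cl H_k$. Hence $\lambda(K)\le1/4$, a contradiction. \qed

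\smallskip
\noindent\textbf{Proof of Corollary \ref{F}.}
A complete space of weight $\kappa$ has type $B(\kappa;\bullet)$, with the whole space as kernel, and this model is a closed subspace of $\kappa^\omega$. So $X\preceq\kappa^\omega$ by Proposition \ref{mil}, and the sufficiency follows from Theorem \ref{A}.

Conversely, let $C^*(X)\cong C^*(\kappa^\omega)$. By Theorem \ref{D}, $X$ is complete. By Theorem \ref{B}, $X\preceq\kappa^\omega$, so the weight of $X$ is at most $\kappa$. Applying Theorem \ref{B} in the other direction, we cover $\kappa^\omega$ by finitely many locally closed sets having balanced embeddings in $X$. One of them has non-empty interior, and so contains a clopen copy of $\kappa^\omega$. A balanced embedding of a closed set has closed image. Hence $X$ contains a closed copy of $\kappa^\omega$, and its weight is $\kappa$. The last assertion follows from Hurewicz's theorem that a Polish space is not $\sigma$-compact if and only if it contains a closed copy of $\omega^\omega$, see \cite[Theorem 7.10]{ke}. \qed

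\begin{thebibliography}{99}

\bibitem{bgp} J. Baars, J. de Groot and J. Pelant, \emph{Function spaces of completely metrizable spaces}, Trans. Amer. Math. Soc. \textbf{340} (1993).

\bibitem{bp} C. Bessaga and A. Pe\l czy\'nski, \emph{Spaces of continuous functions IV}, Studia Math. \textbf{19} (1960), 53--62.

\bibitem{cp} R. Carroy and Y. Pequignot, \emph{A well-quasi-order for continuous functions}, arXiv:2410.13150.

\bibitem{cm} P. Cembranos and J. Mendoza, \emph{The Banach spaces $\ell_\infty(c_0)$ and $c_0(\ell_\infty)$ are not isomorphic}, J. Math. Anal. Appl. \textbf{367} (2010), 461--463.

\bibitem{ch} M. Choban, \emph{Topological structure of subsets of topological groups and their quotient spaces}, Mat. Issled. \textbf{44} (1977), 117--163.

\bibitem{ds} J. Diestel, \emph{Sequences and Series in Banach Spaces}, Springer, 1984.

\bibitem{di} S. Ditor, \emph{On a lemma of Milutin concerning averaging operators in continuous function spaces}, Trans. Amer. Math. Soc. \textbf{149} (1970), 443--452.

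\bibitem{du} J. Dugundji, \emph{An extension of Tietze's theorem}, Pacific J. Math. \textbf{1} (1951), 353--367.

\bibitem{et} A. Etcheberry, \emph{Isomorphism of spaces of bounded continuous functions}, Studia Math. \textbf{53} (1975), 103--127.

\bibitem{hi} G. Higman, \emph{Ordering by divisibility in abstract algebras}, Proc. London Math. Soc. (3) \textbf{2} (1952), 326--336.

\bibitem{ke} A. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{kh} T. Khmyleva, \emph{Isomorphisms of spaces of bounded continuous functions}, Zap. Nauchn. Sem. LOMI \textbf{113} (1981), 243--246.

\bibitem{la} R. Laver, \emph{On Fra\"{\i}ss\'e's order type conjecture}, Ann. of Math. \textbf{93} (1971), 89--111.

\bibitem{ms} E. Marczewski and R. Sikorski, \emph{Measures in non-separable metric spaces}, Colloq. Math. \textbf{1} (1948), 133--139.

\bibitem{mc} E. Michael, \emph{Selected selection theorems}, Amer. Math. Monthly \textbf{63} (1956), 233--238.

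\bibitem{mi} A. Milyutin, \emph{Isomorphism of the spaces of continuous functions over compact sets of the cardinality of the continuum}, Teor. Funkci\u{\i} Funkcional. Anal. i Prilo\v{z}en. \textbf{2} (1966), 150--156.

\bibitem{pe} A. Pe\l czy\'nski, \emph{Linear extensions, linear averagings, and their applications to linear topological classification of spaces of continuous functions}, Dissertationes Math. \textbf{58} (1968).

\bibitem{pl} G. Plebanek, \emph{On isomorphisms of Banach spaces of continuous functions}, Israel J. Math. \textbf{209} (2015), 1--13.

\bibitem{va} V. Valov, \emph{Probability measures and Milyutin maps between metric spaces}, J. Math. Anal. Appl. \textbf{350} (2009), 723--730.

\end{thebibliography}

\end{document}
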